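# On the Non-Perturbative Single-Particle Propagator of Strongly Coupled Fermi Liquids

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the exponential formula of multidimensional bosonization, $G=G_0e^{Q}$, for the exact ground state of a continuum Fermi gas in any dimension $D\ge2$. The fermions have a parabolic dispersion and a strong repulsion of long range. The formula becomes exact as the range diverges, and the thermodynamic limit may be taken first. The exponent $Q$ remains of order one in this limit. For regular interactions we obtain a quasiparticle peak, whose weight $Z$ can take any value between zero and one, together with the complete series of collective-mode satellites. For singular interactions we obtain the momentum distribution and a necessary and sufficient condition for its discontinuity to survive. In particular, we establish the anomalous power law predicted for the logarithmic interaction in two dimensions.

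## I. Introduction

In Landau's theory only a fraction $Z$ of a bare fermion survives as a quasiparticle. Bosonization offers a simple account of this fact. The fermion field is an exponential of Bose fields, so its propagator is the free one multiplied by a Debye–Waller factor $e^Q$, and $Z$ is the value of this factor at large distances.

Building on work of Luther, Haldane, and Houghton and Marston [1], Houghton, Kwon and Marston [2] applied this idea in dimensions greater than one. They computed the fermion propagator to second order in the Landau interaction, and left open its non-perturbative evaluation and the effect of singular interactions. Resummed expressions were then obtained by operator methods [3,4], Ward identities [5] and functional integrals [6]. They predict a Luttinger-like state [4,6,7] for the very long-ranged interactions of Bares and Wen [8]. All of these derivations replace the microscopic Hamiltonian by a model with linearized dispersion, with no bound on the error. Which features of the result are artifacts is still under discussion [9].

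Rigorous results concern other regimes or other quantities. Constructive renormalization establishes Fermi liquid behavior at small coupling [10]. Rigorous bosonization gives the correlation energy in the mean-field regime at fixed volume [11], and results on the energy have recently reached the thermodynamic limit [12]. Energy bounds at strong coupling in a fixed box appear in Ref. [13]. The momentum distribution has been computed by rigorous bosonization for trial states, at fixed volume and with $Z\to1$ [14]. When $Z\to1$, however, $e^Q$ cannot be distinguished at leading order from $1+Q$. We know of no earlier proof of the exponentiation for a microscopic Fermi gas with $D>1$.

Here we give such a proof, in a limit where $Q$ is of order one. First we show, with a variational state and two sum rules, that the collective density modes of the exact ground state are in their vacuum. Next we show that the bare fermion factorizes into a coherent state of these modes and a dressed fermion. Recoil against the collective modes accounts for all of the available kinetic energy, so the Pauli principle forces the dressed fermion to have a sharp Fermi surface. We then obtain the time dependence, and finally apply the result to singular interactions.

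## II. The Strong Coupling Limit

Consider $N$ fermions with $N_s$ spin components on a torus of volume $V=L^D$. The density $n=N/V$ defines the Fermi momentum through $n=N_s|S^{D-1}|k_F^D/[D(2\pi)^D]$. The Hamiltonian is

$$
H=K+U,\qquad K=-\frac1{2n}\sum_j\Delta_j,\qquad U=\frac1{2V}\sum_{q\ne0}v(q)|\rho_q|^2,\qquad \rho_q=\sum_je^{-iq\cdot x_j}. \tag{1}
$$

We use the same expression, with the same $n$, for $N\pm1$ particles. The self-interaction included in $U$ only shifts the chemical potential.

We keep $v$ fixed and let $n\to\infty$. To interpret this limit, take a gas of mass $m$ and fixed density $n_0$ with pair interaction $(n_0/m)\Lambda^{2-2D}v(q/\Lambda)$. Measuring lengths in units of $1/\Lambda$ and energies in units of $n_0\Lambda^{2-D}/m$ gives Eq. (1) with $n=n_0/\Lambda^D$. Thus $n\to\infty$ is the forward scattering limit $\Lambda\to0$. The Landau parameter $F_0(q)=Dn^2v(q)/k_F^2$ diverges in this limit.

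We assume that $v$ is radial, positive and continuous for $q\neq0$, that $\liminf_{q\to0}v>0$, and that $q^2v(q)\le C_M(1+|q|)^{-M}$ for every $M$. We call $v$ *regular* if it is bounded. Examples are $v=v_0|q|^{-\eta}e^{-2|q|}$ with $0\le\eta\le2$ and any $v_0>0$. Writing $\int_q=\int d^Dq/(2\pi)^D$, we define

$$
\omega(q)=|q|\sqrt{v(q)},\qquad a(q)=\frac{v}{2\omega},\qquad \sigma(q)=\frac{q^2}{2\omega}=\frac1{4a},\qquad e_0=\frac12\int_q\omega . \tag{2}
$$

A patch $S$ consists of a spin component and an orthonormal frame, in which the patch momentum is $k_S=(k_F,0,\dots,0)$. We write $\int dS$ for the normalized average over spins and frames. Let $\psi^+=\psi^\dagger$ and $\psi^-=\psi$ be the Fermi fields of the chosen spin. For $f\in C_c^\infty(\mathbb R^D)$ and $\epsilon=\pm$, the operator

$$
c(f)=\int d^Dx\,f(x)\,e^{i\epsilon k_S\cdot x}\,\psi^\epsilon(x), \tag{3}
$$

written in the frame of $S$, creates a particle or a hole in a wave packet near $k_S$. For large $L$ its norm is $\|f\|_2$.

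**Theorem.** *Let $n\to\infty$ and $L\to\infty$ along any sequence. Let $\Psi$ be any normalized ground state of definite total momentum, with energy $E$, and set $H'=H-E-\epsilon k_F^2/2n$. Then for $\epsilon=\pm$ and all $f,g\in C_c^\infty$,*

$$
\int dS\,\Big|\langle c(g)\Psi,e^{-itH'}c(f)\Psi\rangle-\iint d^Dx\,d^Dy\;\bar g(x)f(y)\,G_0(x-y)\,e^{Q(x-y,t)}\Big|\to0, \tag{4}
$$

*where*

$$
G_0(x)=\int_p\theta(p_1)e^{ip\cdot x}=\frac{i}{2\pi}\frac{\delta^{D-1}(x_\perp)}{x_1+i0},\qquad
Q(x,t)=\int_qa(q)\big[\cos(q\cdot x)\,e^{-i\omega(q)t}-1\big]. \tag{5}
$$

*This holds at $t=0$ for every $v$ satisfying our assumptions, and at every $t$ if $v$ is regular.*

Since the sequence is arbitrary, $L$ may be sent to infinity first. The exponent (5) is the collective-mode part of the exponent proposed in Refs. [4–6]. What is new is that Eq. (4) holds for the Hamiltonian (1).

Below, constants $C$ do not depend on $n$ or $L$, and $\hat f(q)=\int fe^{-iq\cdot x}$. The estimates hold along any sequence of orientations of the torus, so they are uniform in $S$. Since $U$ is smooth, so is $\Psi$, and all the commutators we use are well defined.

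## III. Variational Bound on the Energy

Let $\Psi_0$ be a Slater determinant of $N$ plane waves of least kinetic energy $E_0$. In this section we show that

$$
\limsup\,(E-E_0)/V\le e_0 . \tag{6}
$$

The trial state is suggested by the collective variables of Bohm and Pines [15]. We measure the density of the Fermi sea with finite precision, and then displace the particles so as to cancel the fluctuation that was found.

We need two elementary inequalities. Let $B_x$ be the unit ball about $x$, let $\mu$ be a complex measure on the torus, and let $\rho=\sum_j\delta_{x_j}$. For every $q_0$,

$$
\frac1{V^2}\sum_{|q-q_0|\le1}|\hat\mu_q|^2\le\frac CV\int|\mu|(B_x)^2dx,\qquad
\frac1V\int\rho(B_x)^2dx\le\frac C{V^2}\sum_{|q|\le1}|\rho_q|^2 . \tag{7}
$$

The first follows from Parseval's identity for the convolution of $\mu$ with $e^{iq_0\cdot x}1_{B_0}$. For the second, majorize $1_{B_0}$ by a nonnegative Schwartz function whose transform is supported in $|q|\le1$.

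In the Fermi sea, $s_0(q)=\langle|\rho_q|^2\rangle/V$ counts, per unit volume, the occupied states that a shift by $q\neq0$ takes out of the sea. Hence $s_0(q)\le Ck_F^{D-1}|q|$, and the second expression in Eq. (7) has expectation at most $Cn^2$.

**The measurement.** Let $R=k_F^\kappa$, with $\kappa>0$ sufficiently small depending on $D$, and let $\mathcal K=\{0<|q|\le R\}$. Let $\eta$ be a real centered Gaussian field with modes in $\mathcal K$, independent apart from $\eta_{-q}=\bar\eta_q$, and with

$$
\mathbb E|\eta_q|^2=V\sigma_R(q),\qquad \sigma_R=\frac{|q|}{2(\sqrt v+R^{-D-2})}\le\min\big(\sigma,\;k_F^{D-1}|q|\big).
$$

Call its probability density $\mathsf p$, and put $M_\Pi(x_1,\dots,x_N)=\mathsf p(\Pi-\rho|_{\mathcal K})^{1/2}$. Because $\int M_\Pi^2\,d\Pi=1$, the vectors $M_\Pi\Psi_0$ form a mixed state. In it the positions have the law $|\Psi_0|^2$, and $\Pi_q=\rho_q+\eta_q$ with $\eta$ independent of the positions. We have $\int M_\Pi\nabla_jM_\Pi\, d\Pi=0$ and $\int|\nabla_jM_\Pi|^2d\Pi=(4V)^{-1}\sum_{\mathcal K}q^2/\sigma_R$. The kinetic energy of the mixed state is therefore

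$$
E_0+\sum_{q\in\mathcal K}\frac{q^2}{8\sigma_R}=E_0+V\Big[\frac{e_0}2+o(1)\Big]. \tag{8}
$$

**The displacement.** Define a vector field by $n\hat u^0_q=-iq\Pi_q/q^2$, so that $n\,\nabla\cdot u^0=\Pi$. Each component of $nu^0(x)$ is the sum of a Gaussian variable and an independent centered variable $X=\sum_jh(x_j)$, where $\|h\|_\infty\le CR^{D-1}$. Both variances are at most $C\Sigma^2$, with $\Sigma=(Rk_F)^{(D-1)/2}$.

The tails of $X$ obey a bound of the type found by Breuer and Duits [16], which we derive as follows. Let $P_t$ project onto $e^{th/2}$ times the space of occupied orbitals. Then

$$
\frac{d^2}{dt^2}\ln\langle e^{tX}\rangle=\|(1-P_t)hP_t\|_{\rm HS}^2,\qquad
(1-P_t)hP_t=(1-P_t)e^{th/2}(1-P_0)hP_0\,e^{-th/2}P_t .
$$

So the second derivative is at most $e^{2|t|\|h\|_\infty}{\rm Var}\,X$. It follows that $\mathbb E\exp(n|u^0(x)|/\Sigma)\le C$.

Now set $\delta=R\Sigma/n=O\big((R/k_F)^{(D+1)/2}\big)$ and

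$$
u=\Gamma_R*\big(u^0\,1_{|u^0|\le\delta}\big).
$$

Here $\hat\Gamma_R(q)=\hat\Gamma(q/R)$, where $\hat\Gamma$ is smooth and radial, equals one for $|q|\le1$, and vanishes for $|q|\ge2$. Since $\Gamma_R*u^0=u^0$, we have

$$
\|\nabla^ju\|_\infty\le CR^j\delta\quad(j\le2),\qquad n^2\,\mathbb E|u(x)-u^0(x)|^2\le C\Sigma^2e^{-R/2}. \tag{9}
$$

For each $\Pi$ we apply to $M_\Pi\Psi_0$ the unitary change of variables $x_j\to x_j+tu(x_j)$, which preserves antisymmetry. The trial state is the resulting mixture at $t=1$.

**Kinetic energy.** Let $K(t)$ be the kinetic energy of the mixture, and put $\delta'=R^2\delta$, so that $\delta'k_F\to0$. For each particle, the change of variables replaces $|\nabla\Theta|^2$, where $\Theta$ is the wave function, by

$$
\big|(1+t\nabla u)^{-T}\big(\nabla\Theta-\tfrac12\Theta\,\nabla\ln\det(1+t\nabla u)\big)\big|^2 .
$$

For $|t|\delta'\le1/k_F$, the coefficients of this quadratic form have second $t$ derivatives of size $O(\delta'^2)$. Since $K(0)\le Ck_F^2V$, we obtain

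$$
|K(t)-K(0)-tK'(0)|\le C(t\delta'k_F)^2V .
$$

The Pauli principle gives $K(t)\ge E_0$. Choosing $t=-1/(\delta'k_F)$ and using Eq. (8), we find $K'(0)\le C\delta'k_FV$. Therefore $K(1)\le K(0)+o(V)$.

**Interaction energy.** For $q\in\mathcal K$, the displaced density $\rho'$ satisfies

$$
\rho'_q+\eta_q=-iq\cdot[n(u-u^0)]^{\wedge}_q-iq\cdot[u(\rho-n)]^{\wedge}_q+\sum_{l\ge2}\frac1{l!}\sum_j\big(-iq\cdot u(x_j)\big)^le^{-iq\cdot x_j}.
$$

We estimate the three terms in the norm $\big(V^{-2}\sum_{\mathcal K}v\,\mathbb E|\cdot|^2\big)^{1/2}$, using $q^2v\le C$.

- By Eq. (9), the first is at most $C\Sigma e^{-R/4}$.
- The second involves only modes of $\rho-n$ with $|q|\le3R$. By Parseval's identity it is at most $C\delta(R^{D+1}k_F^{D-1})^{1/2}$.
- For the third, cover $\mathcal K$ by $CR^D$ unit balls and apply Eq. (7) to the components of $u^{\otimes l}\rho$. The result is at most $CR^{1+D/2}\delta^2n$.

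Each bound is $O(R^C/k_F)$ and tends to zero for small $\kappa$. By Eq. (7), the modes with $|q|>R$ contribute at most $C_MR^{-M}n^2V$ to the energy, which is $o(V)$ for large $M$. The interaction energy is thus at most $\frac12\sum_{\mathcal K}v\sigma_R+o(V)\le V[e_0/2+o(1)]$. Together with Eq. (8), this proves Eq. (6).

## IV. Sum Rules and Quantized Collective Modes

We now return to the exact ground state. Define the frequency moments

$$
m_l(q)=\frac1{2V}\sum_\pm\langle\rho_{\pm q}\Psi,(H-E)^l\rho_{\pm q}\Psi\rangle ,
$$

and write $s(q)=m_0(q)$. The first and third moments are the double commutators $\langle[A^\dagger,[H,A]]\rangle/2V$ with $A=\rho_q$ and $A=[H,\rho_q]$. Evaluating them gives the standard sum rules [17]:

$$
m_1=\frac{q^2}2,\qquad
\frac{m_3}{m_1}=\frac{q^4}{4n^2}+\frac{3}{n^2N}\Big\langle\sum_j(q\cdot p_j)^2\Big\rangle+\frac1{N^2}\sum_{k\ne0}v(k)\frac{(q\cdot k)^2}{q^2}\big\langle|\rho_{k+q}|^2-|\rho_k|^2\big\rangle ,
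$$

where $p_j=-i\nabla_j$. The term $k=-q$ contains $|\rho_0|^2=N^2$ and supplies $\omega^2$. Dropping the negative terms, we find $m_3/m_1\le\Omega^2\equiv\omega^2+\Delta$, with

$$
\Delta(q)=\frac{q^4}{4n^2}+\frac{6q^2\langle K\rangle}{n^2V}+\frac1{n^2V}\sum_{k\ne0,-q}\omega(k)^2s(k+q).
$$

We claim that $\Delta\to0$ uniformly for bounded $q$. By Eq. (6), $\langle K\rangle\le Ck_F^2V$, which disposes of the second term. Equation (6) also gives $V^{-1}\sum vs\le C$. Since $v$ is bounded below on bounded sets, the sum of $s/(n^2V)$ over any fixed unit ball tends to zero. By Eq. (7), this sum is also bounded uniformly in the position of the ball. The rapid decay of $\omega$ and dominated convergence now give the claim.

Hölder's inequality for the spectral measure yields

$$
s\ge m_1/\Omega,\qquad m_2\le m_1\Omega . \tag{10}
$$

The first inequality gives $\liminf\langle U\rangle/V\ge e_0/2$.

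Apply these results to $K+\lambda U$. Its ground state energy $E(\lambda)$ is concave, with $E'(\lambda)=\langle U\rangle_\lambda\ge0$ for almost every $\lambda$. We have $\liminf\langle U\rangle_\lambda/V\ge e_0/(2\sqrt\lambda)$ for each $\lambda>0$. Fatou's lemma and Eq. (6) then show that $[E(\lambda)-E_0]/V\to\sqrt\lambda\,e_0$. By concavity, $\langle U\rangle$ lies between the left and right difference quotients of $E(\lambda)$ at $\lambda=1$, so it converges as well (Griffiths' argument [18]):

$$
\langle U\rangle/V\to e_0/2,\qquad(\langle K\rangle-E_0)/V\to e_0/2 . \tag{11}
$$

Equation (10) gives $v(\sigma-s)\le\frac12\min(\omega,\sqrt\Delta)$, while Eq. (11) says that $V^{-1}\sum v(s-\sigma)\to0$. Hence

$$
\frac1V\sum_{q\ne0}v\,|s-\sigma|\to0 . \tag{12}
$$

Moreover, by Eq. (10),

$$
0\le m_2-2\omega m_1+\omega^2m_0\le m_1(\Omega-\omega)+\omega^2(s-\sigma). \tag{13}
$$

The spectrum of the density therefore concentrates at the frequency $\omega(q)$.

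To express this in operator form, let $\rho(h)=V^{-1}\sum_{q\ne0}\hat h(q)\rho_{-q}$ and $\sigma[h]=\int_q\sigma|\hat h|^2$. Let $\mathcal T$ be the space of real functions $h$ for which $\hat h$ is continuous, with compact support not containing $q=0$. For such $h$, $\rho(h)=\sum_jh_L(x_j)$, where the periodic function $h_L$ converges to $h$ locally uniformly, together with all derivatives. We drop the subscript $L$, and write $\omega h$ and $h/\omega$ for the functions with transforms $\omega\hat h$ and $\hat h/\omega$.

The vectors $\rho_q\Psi$ have different momenta, so they are orthogonal. Equations (12) and (13) then give, for $h,h'\in\mathcal T$,

$$
\big\|[H,\rho(h)]\Psi-\rho(\omega h)\Psi\big\|\to0,\qquad
\Big\|\Big(\frac1n\sum_j\nabla h\cdot\nabla h'(x_j)-\int\nabla h\cdot\nabla h'\Big)\Psi\Big\|\to0 . \tag{14}
$$

In the second relation the zero mode of $\nabla h\cdot\nabla h'$ gives the integral, and the other modes contribute $O(1/n)$ in norm.

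Now define $b(h)=\rho(h)-[H,\rho(h/\omega)]$. Since $[H,\rho(h)]=-\frac1{2n}\sum_j(\Delta h+2\nabla h\cdot\nabla)_j$, we have

$$
b+b^\dagger=2\rho(h),\qquad\|b\Psi\|\to0,\qquad
[b,e^{ir\rho(h)}]\Psi=2ir\,\sigma[h]\,e^{ir\rho(h)}\Psi+o(1). \tag{15}
$$

Thus $b$ acts as a boson annihilation operator and $\Psi$ as its vacuum. In particular $\frac d{dr}\langle e^{ir\rho(h)}\rangle=-r\sigma[h]\langle e^{ir\rho(h)}\rangle+o(1)$. So $\rho(h)$ converges in law to a Gaussian of variance $\sigma[h]$, and by Eq. (12) its second moment converges too.

## V. Bosonization and the Stability of the Fermi Surface

Having identified the bosons, we add a particle or a hole. We have

$$
[\rho(h),c(f)]=\epsilon\,c(hf),\qquad \big\|\big[[H,\rho(h)],c(f)\big]\big\|=O(k_F/n).
$$

The second expression tends to zero because $D\ge2$. Hence $b\,c(f)\Psi=\epsilon\,c(hf)\Psi+o(1)$. The last relation in each of Eqs. (14) and (15) also holds with $\Psi$ replaced by $c(f)\Psi$, because one particle changes $n^{-1}\sum_j\nabla h\cdot\nabla h'$ by $O(1/n)$.

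For $0\le r\le1$, put $f_r=e^{i\epsilon(1-r)h/2}f$, $g_r=e^{-i\epsilon(1-r)h/2}g$ and $T(r)=\langle c(g_r)\Psi,e^{ir\rho(h)}c(f_r)\Psi\rangle$. In $T'(r)$ write $\rho(h)=(b+b^\dagger)/2$, and move $b$ to the right and $b^\dagger$ to the left. The commutators with the two Fermi operators cancel the derivatives of $f_r$ and $g_r$. What remains is $T'=-r\sigma[h]T+o(1)$, uniformly in $r$. Integration gives

$$
\langle c(g)\Psi,e^{i\rho(h)}c(f)\Psi\rangle=e^{-\sigma[h]/2}\,\langle c(e^{-i\epsilon h/2}g)\Psi,\;c(e^{i\epsilon h/2}f)\Psi\rangle+o(1). \tag{16}
$$

**Averaging over patches.** Choose any sequence of measurable weights $0\le\chi(S)\le1$, which may depend on $n$ and $L$. From now on, inner products and squared norms of fermion vectors are integrated against $\chi\,dS$. It suffices to prove Eq. (4) with this weight and without the absolute value. Indeed, we may then take $\chi$ to be the indicator of the set where the real or imaginary part of the error has a given sign. It also suffices to find, within any subsequence, a further subsequence along which this holds.

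Let $n_k$ be the momentum distribution of $\Psi$. Then

$$
\langle c(g)\Psi,c(f)\Psi\rangle=\int\chi\,dS\;\frac1V\sum_k\nu_k\,(\bar{\hat g}\hat f)\big(\epsilon(k-k_S)\big),
$$

where $\nu_k=1-n_k$ for particles and $\nu_k=n_k$ for holes. Along a subsequence $\int\chi\,dS\to\bar\chi$, and by weak compactness

$$
\langle c(g)\Psi,c(f)\Psi\rangle\to\iint\bar g(x)f(y)\,\gamma^\epsilon(x-y),\qquad\gamma^\epsilon(x)=\int_p\nu^\epsilon(p)e^{ip\cdot x}. \tag{17}
$$

Here $\nu^\epsilon\ge0$ and $\nu^+(p)+\nu^-(-p)=\bar\chi$. The function $Q(x,0)$ is smooth, so we may define the distribution $\gamma_0^\epsilon=\gamma^\epsilon e^{-Q(\cdot,0)}$. We shall show that it is the density matrix of a fermion with a sharp Fermi surface.

**Factorization.** Let $\mathcal F$ be the boson Fock space over $L^2(d^Dq/(2\pi)^D)$, with vacuum $|0\rangle$ and annihilation operators $A(\alpha)$. Set $\beta=0$ if $v$ is regular and $\beta=1$ otherwise, and define

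$$
\alpha_y(q)=\epsilon\sqrt{a}\,(e^{-iq\cdot y}-\beta),\qquad W_y=e^{A^\dagger(\alpha_y)-A(\alpha_y)},\qquad|y\rangle=W_y|0\rangle,
$$

$$
\Phi(h)=A(\sqrt\sigma\,\hat h)+A^\dagger(\sqrt\sigma\,\hat h)+\epsilon\beta h(0).
$$

In both cases $\alpha_y$ is square integrable and smooth in $y$. The fields $\Phi(h)$ commute with each other. Since $a\sigma=1/4$, we have $W_y^\dagger\Phi(h)W_y=\Phi(h)+\epsilon[h(y)-\beta h(0)]$, and

$$
\langle x|e^{i\Phi(h)}|y\rangle=e^{Q(x-y,0)}\,e^{-\sigma[h]/2}\,e^{i\epsilon[h(x)+h(y)]/2}. \tag{18}
$$

To a finite list $X=\{(h_l,f_l)\}$, with $h_l\in\mathcal T$ and $f_l\in C_c^\infty$, we associate a fermion vector and an $\mathcal F$-valued function:

$$
I_nX=\sum_le^{i\rho(h_l)}c(f_l)\Psi,\qquad(IX)(y)=\sum_lf_l(y)\,e^{i\Phi(h_l)}|y\rangle .
$$

Equations (16)–(18) combine to give

$$
\langle I_nX',I_nX\rangle\to\mathcal B(IX',IX),\qquad
\mathcal B(\Xi',\Xi)=\iint\gamma^\epsilon_0(x-y)\,\langle\Xi'(x)|\Xi(y)\rangle . \tag{19}
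$$

This is the bosonization identity. A bare fermion at $y$ is a dressed fermion, described by $\gamma_0^\epsilon$, times the coherent state $|y\rangle$.

The functions $IX$ supported in a given ball $B$ are dense in $L^2(B;\mathcal F)$. To see this, suppose that $\Xi$ is orthogonal to all of them. For almost every $y$, $\Xi(y)$ is then orthogonal to the exponential vectors $e^{A^\dagger(\alpha)}|0\rangle$ with $\alpha=\alpha_y+i\sqrt\sigma\hat h$, for a countable dense set of $h$. The functions $\sqrt\sigma\hat h$ are dense in the real subspace $\{\alpha(-q)=\bar\alpha(q)\}$, whose complex span is all of $L^2$. The overlap is an entire function of $\alpha$, so it vanishes identically, and $\Xi(y)=0$.

The form $\mathcal B$ is bounded on $L^2(B;\mathcal F)$. Indeed, convolution with $\gamma^\epsilon$ has norm at most one, and multiplying its kernel by $e^{ip\cdot(x-y)}$ does not change the norm. On a bounded set, $e^{-Q(\cdot,0)}$ is an absolutely convergent superposition of such plane waves.

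By Eq. (19), $\mathcal B$ is nonnegative on a dense set, and therefore on all of $L^2(B;\mathcal F)$. Taking $\Xi(y)=f(y)|0\rangle$ shows that $\gamma_0^\epsilon$ is a positive definite distribution. By the Bochner–Schwartz theorem it is the Fourier transform of a positive tempered measure $\nu_0^\epsilon$. Multiplying $\gamma^+(x)+\gamma^-(-x)=\bar\chi\,\delta(x)$ by $e^{-Q(x,0)}$ gives $\nu_0^+(p)+\nu_0^-(-p)=\bar\chi$. The dressed fermion therefore obeys the Pauli principle:

$$
\nu^\epsilon=\nu_0^\epsilon*\mathsf P,\qquad0\le\nu_0^\epsilon\le\bar\chi . \tag{20}
$$

Here $\mathsf P$ is the symmetric probability law with characteristic function $e^{Q(x,0)}$. It describes the total momentum of a Poisson cloud of bosons of intensity $a(q)$. Its first component $Y$ has

$$
\mathbb EY=0,\qquad \mathbb EY^2=\int_qa\,q_1^2=e_0/D .
$$

**Sharpness.** First take $\chi=1$. Averaging a compactly supported test function over frames averages it over a sphere of radius $|k|$, which becomes flat as $k_F\to\infty$. Hence $\nu^\epsilon$ depends only on $p_1$, and for continuous $F$ of compact support,

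$$
\frac{k_F}{DN}\sum_{k,\,\rm spin}n_k\,F(k_F-|k|)\to\int\nu^-(p_1)F(p_1)\,dp_1 . \tag{21}
$$

The function $\nu_0^\epsilon$ also depends only on $p_1$, because $\gamma_0^\epsilon$ inherits from $\gamma^\epsilon$ its invariance under multiplication by $e^{ip_\perp\cdot x}$.

Let $n^0_k$ be the occupation numbers of $\Psi_0$, and $k_*=k_F+O(1/L)$ its largest momentum. Conservation of particle number gives

$$
\frac{\langle K\rangle-E_0}V=\frac1{2N}\sum_{k,\,\rm spin}|k^2-k_*^2|\,|n_k-n_k^0| .
$$

Restrict the sum to a shell of fixed width, use Eqs. (11) and (21), and then let the width grow. The result is

$$
\mathcal E[\nu^-]\le\frac{e_0}{2D},\qquad\text{where}\quad
\mathcal E[\nu]=\int|p|\,|\nu(p)-\theta(p)|\,dp . \tag{22}
$$

We can also compute $\mathcal E[\nu^-]$ from Eq. (20). Write $p_\pm=\max(\pm p,0)$. Since $\mathbb EY=0$, the function $e(p)=\mathbb E(p+Y)_\pm-p_\pm$ is the same for both signs. It is nonnegative, and its integral is $\mathbb EY^2/2$. Therefore

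$$
\mathcal E[\nu^-]=\int\Big[\nu_0^-(p)\,\mathbb E(p+Y)_-+\big(1-\nu_0^-(p)\big)\,\mathbb E(p+Y)_+\Big]dp
=\mathcal E[\nu_0^-]+\frac{e_0}{2D}. \tag{23}
$$

Comparing Eqs. (22) and (23), we find $\mathcal E[\nu_0^-]=0$. Hence $\nu_0^\pm=\theta(p_1)$.

For a general weight, the functions $\nu_0^\epsilon$ belonging to $\chi$ and to $1-\chi$ add up to $\theta(p_1)$. They are nonnegative and bounded by $\bar\chi$ and $1-\bar\chi$ respectively. Therefore

$$
\nu_0^\epsilon=\bar\chi\,\theta(p_1),\qquad\gamma^\epsilon=\bar\chi\,G_0\,e^{Q(\cdot,0)} . \tag{24}
$$

This proves the theorem at $t=0$.

## VI. Fermion Propagator and Quasiparticle Weight

We now take $v$ regular, so that $\beta=0$, and show that $H'$ acts as the free boson Hamiltonian $H_B=\int_q\omega A_q^\dagger A_q$. By Eq. (24), $\mathcal B(\Xi',\Xi)=\bar\chi\langle\Xi',\theta(-i\partial_1)\Xi\rangle$, which has norm at most one on $L^2(\mathbb R^D;\mathcal F)$.

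For a sequence of fermion vectors, write $\Theta\simeq\Xi$ if $\|\Xi-IX\|$ and $\limsup\|\Theta-I_nX\|$ can be made simultaneously as small as we wish by a choice of $X$. This relation is linear and is preserved under norm approximation on both sides. By Eq. (19), inner products of such sequences converge to $\mathcal B$. In particular, $\limsup\|\Theta\|\le\|\Xi\|$.

We first extend the correspondence to one power of the density. Suppose that $\hat w$ is continuous for $q\neq0$ and that $|\hat w|^2\le Cv$. Then for $h\in\mathcal T$,

$$
e^{i\rho(h)}c(f)\rho(w)\Psi\simeq f(y)\,e^{i\Phi(h)}W_y\Phi(w)|0\rangle . \tag{25}
$$

Complex $w$ are included by linearity. To prove Eq. (25), note that Eq. (12) gives $\|\rho(w)\Psi\|^2\to\sigma[w]=\|\Phi(w)|0\rangle\|^2$. Cutting off $\hat w$ therefore reduces the claim to $w\in\mathcal T$. For such $w$, $\rho(w)$ converges both in law and in second moment, so its square is uniformly integrable. We may then replace $\rho(w)$ by $(e^{ir\rho(w)}-1)/ir$, and similarly $\Phi(w)$, with errors that vanish as $r\to0$. The claim now follows from

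$$
c(f)e^{ir\rho(w)}=e^{ir\rho(w)}c(e^{-i\epsilon rw}f),\qquad W_ye^{ir\Phi(w)}=e^{ir\Phi(w)}e^{-i\epsilon rw(y)}W_y .
$$

Next, let $\hat w_y(q)=v(q)e^{-iq\cdot y}$, so that $\rho(w_y)$ is the potential at $y$. Put $\bar v=V^{-1}\sum_{q\neq0}v$, which tends to $\int_qv$. The commutators with the Hamiltonian are

$$
\begin{aligned}
{}[K,c(f)]&=\epsilon\frac{k_F^2}{2n}c(f)+O(k_F/n),\\
[U,c(f)]&=\int d^Dy\,f(y)e^{i\epsilon k_S\cdot y}\psi^\epsilon(y)\Big[\epsilon\rho(w_y)+\frac{\bar v}2\Big],\\
[H,e^{i\rho(h)}]&=e^{i\rho(h)}\Big(i[H,\rho(h)]+\frac1{2n}\sum_j|\nabla h(x_j)|^2\Big).
\end{aligned} \tag{26}
$$

To separate the two factors in the second line, choose $\zeta\in C_c^\infty$ equal to one on the support of $f$. Expand $\zeta(y)w_y=\sum_pe^{ip\cdot y}w^p$ in a Fourier series on a cube containing the support of $\zeta$. The coefficients are $\hat w^p(q)={\rm const}\cdot v(q)\hat\zeta(p+q)$. Because $v$ is bounded and decays rapidly, $\sup_q|\hat w^p|^2/v$ decays rapidly in $p$. Hence $\sum_pc(fe^{ip\cdot y})\rho(w^p)\Psi$ converges absolutely, uniformly in $n$ and $L$, and Eq. (25) applies term by term.

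Equations (14), (25) and (26) now give

$$
H'e^{i\rho(h)}c(f)\Psi\simeq f(y)\,e^{i\Phi(h)}W_y\Big[i\Phi(\omega h)+\frac12\int|\nabla h|^2+\epsilon\Phi(w_y)+\frac12\int_qv\Big]|0\rangle . \tag{27}
$$

On the boson side, the identities $\omega\sqrt a=v\sqrt\sigma$, $\omega a=v/2$ and $\omega\sigma=q^2/2$ imply

$$
W_y^\dagger H_BW_y=H_B+\epsilon\Phi(w_y)+\frac12\int_qv,\qquad
H_Be^{i\Phi(h)}|0\rangle=e^{i\Phi(h)}\Big[i\Phi(\omega h)+\frac12\int|\nabla h|^2\Big]|0\rangle .
$$

The right-hand side of Eq. (27) is therefore $f(y)H_Be^{i\Phi(h)}|y\rangle$. In other words,

$$
H'I_nX\simeq H_BIX . \tag{28}
$$

We pass from generators to propagators by Trotter's method [19]. For nonreal $z$, the functions $(H_B-z)IX$ are dense. This follows from the analyticity argument of Section V, applied to $(H_B-z)e^{A^\dagger(\alpha)}|0\rangle$, because $\omega$ is bounded and the exponential vectors span a core for $H_B$.

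Let $\Xi_f(y)=f(y)|y\rangle$, and choose $X$ with $\|(H_B-z)IX-\Xi_f\|<\tau$. By Eq. (28), $\limsup\|(H'-z)I_nX-c(f)\Psi\|\le\tau$. Both resolvents have norm at most $1/|{\rm Im}\,z|$, and $\tau$ is arbitrary. Therefore

$$
(H'-z)^{-1}c(f)\Psi\simeq(H_B-z)^{-1}\Xi_f .
$$

So the Stieltjes transforms of the spectral measures of $c(f)\Psi$ converge. Their total masses converge to the mass of the limit, by Eq. (19). The measures therefore converge weakly, and their Fourier transforms converge. Polarizing in $f$, we obtain

$$
\langle c(g)\Psi,e^{-itH'}c(f)\Psi\rangle\to\bar\chi\iint\bar g(x)f(y)\,G_0(x-y)\,\langle x|e^{-itH_B}|y\rangle .
$$

The coherent state overlap on the right is $e^{Q(x-y,t)}$. This completes the proof of the theorem.

Expanding the exponential displays the limiting spectral function. For a particle or hole at $|k|=k_F+\xi$, with excitation energy $\varepsilon$, it is

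$$
\mathcal A^\epsilon(\xi,\varepsilon)=Z\sum_{l=0}^\infty\frac1{l!}\int_{q_1}\!\!\cdots\!\int_{q_l}\prod_{j=1}^la(q_j)\;
\theta\Big(\epsilon\xi-\sum_jq_{j\parallel}\Big)\,\delta\Big(\varepsilon-\sum_j\omega(q_j)\Big), \tag{29}
$$

where $q_\parallel$ is the component along $k_S$ and

$$
Z=\exp\Big[-\int_q\frac{\sqrt{v(q)}}{2|q|}\Big]. \tag{30}
$$

The term $l=0$ is the quasiparticle peak. The others form a Poisson series of satellites, of the kind found by Langreth for a core hole and used in the cumulant approximation [20]. Here they include recoil and Pauli blocking, and every term survives in the limit.

Multiplying $v$ by $\lambda$ replaces $Z$ by $Z^{\sqrt\lambda}$, so every weight in $(0,1)$ occurs. For the spinless two-dimensional fermions of Ref. [2], Eq. (30) reads

$$
\ln Z=-\frac1{k_F}\int_0^\infty dq\,\sqrt{F_0(q)/2}.
$$

No finite order of the expansion in $F_0$ reproduces this dependence.

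## VII. Singular Interactions

The equal-time result of Section V did not require $v$ to be bounded. By Eqs. (20), (21) and (24), the limiting momentum distribution at $|k|=k_F+\xi$ is

$$
\mathsf n(\xi)={\rm Prob}(Y>\xi). \tag{31}
$$

The bosons with $|q|>q_c$ make an independent contribution to $Y$. Its law is absolutely continuous, except for an atom at zero of weight $\exp(-\int_{|q|>q_c}a)$. Adding an independent variable cannot increase the largest atom. If $\int_qa=\infty$, letting $q_c\to0$ shows that $Y$ has no atom. Otherwise we may set $q_c=0$. Thus

$$
\mathsf n\ \text{is discontinuous at the Fermi surface}\iff\int_q\frac{\sqrt{v(q)}}{|q|}<\infty , \tag{32}
$$

and the jump is then given by Eq. (30). It survives for the Coulomb singularities $v\sim1/|q|$ in two dimensions and $v\sim1/q^2$ in three.

The logarithmic interaction in two dimensions [8] violates the condition. Suppose that $\omega(q)=\omega_p+O(|q|)$ with $\omega_p>0$. In physical units this is a gas of fixed density and fixed charge, in which only the cutoff $\Lambda$ on momentum transfers tends to zero. Equation (5) becomes

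$$
Q(x,0)=-\frac1{4\pi}\int_0^\infty\frac{dq}q\,\omega(q)\,\big[1-J_0(q|x|)\big].
$$

For $\omega=\omega_pe^{-|q|}$ we may differentiate in $r=|x|$ and use $\int_0^\infty e^{-q}J_1(qr)\,dq=[1-(1+r^2)^{-1/2}]/r$. This gives

$$
e^{Q(x,0)}=\Big(\frac2{1+\sqrt{1+x^2}}\Big)^{\alpha},\qquad
\alpha=\frac{\omega_p}{4\pi}=\frac{\omega_p}{2N_sE_F}, \tag{33}
$$

where $E_F=k_F^2/2n$. The last form of $\alpha$ is independent of our choice of units.

For any other cutoff, $Q$ changes by a bounded function that tends to a constant, by dominated convergence. So $e^{Q}\sim C_0|x|^{-\alpha}$ with the same exponent. Fourier inversion in Eq. (31) gives

$$
\mathsf n(\xi)=\frac12-\frac1\pi\int_0^\infty\frac{dx}x\,e^{Q(x,0)}\sin\xi x .
$$

For $\alpha<1$, rescaling $x$ and applying dominated convergence yields

$$
\mathsf n(\xi)-\frac12\sim-\frac{C_0}{\pi\alpha}\,\Gamma(1-\alpha)\sin\frac{\pi\alpha}2\;{\rm sgn}(\xi)\,|\xi|^\alpha\qquad(\xi\to0). \tag{34}
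$$

For $\alpha>1$, $e^Q$ is integrable along a line, and $\mathsf n$ is continuously differentiable. The Luttinger-like momentum distribution predicted in Refs. [6,7] is thus the scaling limit of that of the exact ground state.

## VIII. Discussion

We did not linearize the dispersion, discard scattering between patches, or assume a Fermi liquid form for the ground state. The sharp Fermi surface of the dressed fermion follows from the equality of two numbers: the excess kinetic energy of the ground state, Eq. (22), and the recoil energy of the boson cloud, Eq. (23).

The theorem resolves any fixed fraction of the momentum scale $\Lambda$ and of the collective-mode energy. It gives no rate of convergence, and it does not exclude structure on finer scales, such as Kohn–Luttinger pairing. The Fermi velocity $k_F/n$ tends to zero in our units, so the dispersion and width of the quasiparticle peak also lie below this resolution. In particular, we have not proved the $\omega^2\ln|\omega|$ damping law obtained perturbatively in Ref. [2].

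For singular interactions we have proved only the equal-time formula. The time dependence involves the long-wavelength fluctuations of the potential, measured by $\sum v^2s$, whereas Eq. (12) controls only $\sum vs$. A bound on these fluctuations is what our argument would need in order to extend Eq. (29) to the Coulomb singularity.
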